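\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=20truemm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\Prob}{\mathrm{Pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
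\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Random hyperelliptic curves and their $\alpha_p$-torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{ordinary curves, $a$-numbers, Cartier operator, arithmetic statistics}
\subjclass{11G20, 14G17, 14H40, 14L15}

\begin{abstract}
Let $\F_q$ be any finite field of odd characteristic $p$. We determine the limiting distribution, as the genus grows, of the $a$-number of a hyperelliptic curve over $\F_q$, that is, of the dimension of its space of $\alpha_p$-torsors. In particular, the proportion of ordinary hyperelliptic curves tends to $(1-q^{-1})(1-q^{-3})\cdots(1-q^{2-p})$. This answers a question of Cais, Ellenberg and Zureick-Brown for every odd $q$, prime fields included. We deduce it from an equidistribution theorem for the symplectic bundle of locally exact differentials.
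\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By the work of Lang, Rosenlicht, Serre and Nori, the finite abelian torsors over a smooth projective curve $X$ over an algebraically closed field of characteristic $p$ are governed by its Jacobian: the abelianized fundamental group scheme $\pi^{\mathrm N}(X)^{\mathrm{ab}}$ is $\varprojlim_n J_X[n]$. Cais and Otabe \cite{CO} extend this class field theory to ramified torsors, and they compute the modulus of an $\alpha_p$-torsor from the poles of an exact differential. For the trivial modulus, this is the classical identification
\begin{equation}\label{eq:alphap}
\operatorname{Hom}(\pi^{\mathrm N}(X)^{\mathrm{ab}},\alpha_p)\simeq H^1_{\mathrm{fppf}}(X,\alpha_p)\simeq\{\omega\in H^0(X,\Omega^1_X):\mathcal C\omega=0\},
\end{equation}
in which $\mathcal C$ is the Cartier operator \cite[III, Proposition 4.14]{Milne}. The dimension of \eqref{eq:alphap} is the {\em $a$-number} $a(X)$. It vanishes exactly when $\pi^{\mathrm N}(X)^{\mathrm{ab}}$ has no local-local part, that is, when $X$ is ordinary.

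Class field theory does not say what these groups look like for a typical function field. Away from $p$, that is the subject of the Cohen--Lenstra heuristics, whose moments are known over large finite fields \cite{EVW,LL}. At $p$, the problem was posed by Cais, Ellenberg and Zureick-Brown \cite[\S1]{CEZB}. Let $\calH_n$ be the set of monic squarefree $f\in\F_q[x]$ of degree $n$, and let $X_f$ be the curve $y^2=f(x)$. They ask whether, for fixed $q$, the proportion of $f\in\calH_n$ with $X_f$ ordinary has a limit, and what the limit is; they ask the same about the $a$-number. Their model of random Dieudonn\'e modules predicts $\prod_{i\ge1}(1-q^{1-2i})$, but their experiments point to $2/3$ for $q=3$ and to $(1-5^{-1})(1-5^{-3})$ for $q=5$.

In this paper we answer these questions for all odd $q$:

\begin{thm}\label{thm:main}
Let $q$ be any power of an odd prime $p=2d+1$. For every $a\ge0$, the proportion of $f\in\calH_n$ with $a(X_f)=a$ tends to a limit $P_a$ as $n\to\infty$, and
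\begin{equation}\label{eq:main}
\sum_{a\ge0}P_az^a=\prod_{i=1}^{d}\frac{(1-q^{1-2i})(1+q^{-i}z)}{1-q^{-d-i}z}.
\end{equation}
In particular, the proportion of ordinary curves tends to $\prod_{i=1}^{d}(1-q^{1-2i})$.
\end{thm}

\begin{rem}
The closest earlier work is that of Garton, Thunder and Weir \cite{GTW}. For $p=3$, they express the $a$-number through the successive minima of a lattice of rank two, and compute its distribution for {\em cubefree} $f$. For squarefree $f$ they obtain bounds, and conjecture that $P_0=1-q^{-1}$ and $P_a=q^{1-2a}(1-q^{-2})$ for $a>0$. This conjecture is the case $d=1$ of \eqref{eq:main}. Their method uses the fact that $\mathcal C$ depends linearly on $f$ when $p=3$; in general the dependence has degree $d$. Sankar \cite{Sankar} treats Artin--Schreier curves, and superelliptic curves in characteristic two.

Theorem \ref{thm:main} confirms both experimental values of \cite{CEZB}. If one formally sets $d=\infty$ in \eqref{eq:main}, one obtains the distribution of $a$-numbers of random Dieudonn\'e modules. So for every odd $q$, hyperelliptic curves are ordinary strictly more often than that model predicts.
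\end{rem}

The product is truncated because the problem is controlled by a symplectic group of bounded rank. Consider the sheaf of locally exact differentials on $X_f$, with Raynaud's pairing \cite[\S4]{Raynaud}. The anti-invariant part of its direct image on the Frobenius twist of $\mathbb P^1$ has rank $2d$, and splits as
\begin{equation}\label{eq:split}
\bigoplus_{i=1}^d\scrO(-1+\lambda_i)\oplus\scrO(-1-\lambda_i),\qquad\lambda_1\ge\dots\ge\lambda_d\ge0.
\end{equation}
Thus $a(X_f)=\sum\lambda_i$. What we actually prove is the following finer statement.

\begin{thm}(cf.\ Theorem \ref{thm:equi})\label{thm-intro:equi}
As $n\to\infty$, the splitting type $\lambda$ in \eqref{eq:split} becomes equidistributed among the $\Sp_{2d}$-bundles on $\mathbb P^1_{\F_q}$, each weighted by the inverse of its number of automorphisms.
\end{thm}

Point counts based on the Lefschetz trace formula lose a factor $C^n$ through Betti numbers, and so need $q$ to be large. We use no cohomology of moduli spaces. Our starting point, in \S\ref{sec:exact}, is that multiplying $f$ by a prime $v$ changes \eqref{eq:split} by a Hecke modification along a Lagrangian subspace $\ell_f(v)$ of the fibre at $v$. If $\ell_f(v)$ were uniformly distributed, the theorem would follow from the spectral gap for Hecke operators.

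In \S\ref{sec:level} we show that the $\ell_f(v)$ are jointly uniform up to a factor $q^{\eps n}$; see Theorem \ref{thm:flat}. This rests on an upper bound for the number of polynomial solutions of a system of equations (\S\ref{sec:count}), and on the action of the Witt algebra on $\fsp_{2d}$.

Such a factor can hide a constant bias at every prime, so one modification is not enough. The main step, in \S\ref{sec:hecke}, is that {\em two} are enough. After averaging over the smaller prime, only an exponentially small set of Lagrangians at the larger prime can produce a bias, and Theorem \ref{thm:flat} shows that this set is avoided. In \S\ref{sec:limit} we find suitable pairs of primes in a typical $f$, and conclude by descending through their possible sizes.

\begin{rem}
\hspace{1em}
\begin{enumerate}
\item The upper bound of \S\ref{sec:count} is a tool, for which we claim no priority. Its source is the logarithmic gain from jets of high order, used by Demailly \cite{Demailly} for jet differentials and recently in the list decoding of Reed--Solomon codes \cite{BCPZZ,Jeronimo}. We combine this with a multiplicity argument in the style of Diophantine approximation, and give a full proof valid in small characteristic. Passing from a lossy upper bound to equidistribution by a spectral gap goes back to Linnik; see \cite{EMV}. Extracting prime factors by the Tur\'an--Kubilius inequality is a standard device; see for instance \cite{Katai}.
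\item We prove convergence in distribution, not convergence of moments. The questions of \cite{CEZB} on the full distribution of the $p$-rank and on the group $J_X[p](\F_q)$ are not addressed here.
\end{enumerate}
\end{rem}

\section*{Notation and conventions}

\begin{itemize}[leftmargin=*]
\item We fix a power $q$ of an odd prime $p=2d+1$, and put $N=pd=\dim\Sp_{2d}$. Implied constants depend only on $q$, unless we say otherwise.

\item We put $A=\F_q[x]$, $L=\F_q(x)$, $t=x^p$, $\scrO=\F_q[t]$ and $K=\F_q(t)$, and regard $A$ as the free $\scrO$-module on $1,x,\dots,x^{p-1}$. The degree in $x$ is $\deg$, and the degree in $t$ is $\deg_t$. The degree of a vector or matrix over $K$ is the largest degree of an entry. A {\em prime} is a monic irreducible $v\in A$. It determines the prime $v^p$ of $\scrO$, with completion $K_v\supset\scrO_v$ and with residue field of order $|v|=q^{\deg v}$.

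\item Probabilities and averages over finite sets are uniform, and $\Prob_n$ refers to $f\in\calH_n$. Recall that $\#\calH_n=q^n-q^{n-1}$ for $n\ge2$.

\item Given integers $n_1,\dots,n_s$, put $\delta(\xi)=\max_i(\deg_t\xi_i-n_i)$ for $\xi\in K^s$. Every finitely generated $\scrO$-submodule of $K^s$ has a {\em reduced basis} $(\gamma_j)$, meaning that $\delta(\sum a_j\gamma_j)=\max_j(\deg_ta_j+\delta(\gamma_j))$. The $\delta(\gamma_j)$ are the successive minima. If the module has rank $s$ and all $n_i=0$, then their sum is the degree of the determinant, and the dual basis is reduced with the opposite degrees.
\end{itemize}

\section{Exact differentials}\label{sec:exact}

Put $\partial=\dd/\dd x$ and $\sfc=-\partial^{p-1}$. The map $\sfc\colon L\to K$ is $K$-linear and extracts the coefficient of $x^{p-1}$, so that $\mathcal C(\phi\,\dd x)=\sfc(\phi)^{1/p}\dd x$. The $K$-vector space $V=\Ker\sfc=\partial L$ has dimension $2d$, and carries the alternating form
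\[
\langle\partial\phi,\partial\psi\rangle=\sfc(\phi\,\partial\psi).
\]
For $0\le i,j\le p-2$, the constant $\langle x^i,x^j\rangle$ is nonzero exactly when $i+j=p-2$. For $u\in A$ we put $V(u)=V\cap uA$.

\begin{lem}\label{lem:dual}
Let $f$ be squarefree and $u\mid f^{p-1}$. Then $V(u)$ has codimension $\deg u$ in $V(1)$ over $\F_q$, and its dual lattice is $f^{-p}V(f^{p-1}/u)$.
\end{lem}

\begin{proof}
We may extend the constants and work locally. Since $\sfc$ commutes with translations of $x$, we may work at $t=0$. If $u$ vanishes there to order $i\le p-1$, then $V(u)$ has the local basis $tx^l$ ($0\le l<i$), $x^l$ ($i\le l\le p-2$). Both claims follow.
\end{proof}

For $f$ monic and squarefree, put $\Lambda_f=V(f^d)$. By Lemma \ref{lem:dual}, the form $f^{-p}\langle\ ,\ \rangle$ is perfect on $\Lambda_f$. Rescaling and reordering the $x^i$ gives a symplectic basis $e_1,\dots,e_{2d}$ of $\Lambda_1$, which we use to identify $V$ with $K^{2d}$. Let $\Lag_v$ be the set of Lagrangian subspaces of $\Lambda_1/v^p\Lambda_1$. It contains $\mathcal L_v=\Lambda_v/v^p\Lambda_1$, and $\Lambda_f$ consists of the elements of $\Lambda_1$ that reduce into $\mathcal L_v$ for all $v\mid f$.

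Fix $e\in\{0,1\}$ for the rest of the paper; we will prove Theorem \ref{thm:main} for $n\equiv e\bmod 2$. Put
\[
M_\infty=\{\phi\in V\otimes_KK_\infty:\deg\phi\le-2-ed\}.
\]
For $e=0$ this lattice has the basis $t^{-1}x^i$ ($0\le i\le p-2$). For $e=1$ it has the basis $t^{-1}x^i$ ($i<d$), $t^{-2}x^i$ ($i\ge d$). Hence $t^{2+e}\langle\ ,\ \rangle$ is perfect on $M_\infty$. For $f\in\calH_n$, with $n$ of either parity, the pair $(\Lambda_f,M_\infty)$ thus defines a vector bundle $\mathcal E_f$ on the projective $t$-line, with a perfect alternating pairing into $\scrO(-n-e-2)$.

A {\em type} is a sequence $\lambda_1\ge\dots\ge\lambda_d\ge0$ whose terms all lie in $\Z$ (an {\em even} type) or all lie in $\frac12+\Z$ (an {\em odd} type). By Grothendieck's classification of bundles on $\mathbb P^1$, which holds for $\mathrm{GSp}_{2d}$ over any field \cite{MT}, there are a unique type $\lambda=\lambda(f)$ and a similitude $g_f$ of $V$ with multiplier $f^p$ such that
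\[
g_f\Lambda_1=\Lambda_f,\qquad g_f^{-1}M_\infty=t^{-(n+e)/2-1}\operatorname{diag}(t^{\lambda_1},\dots,t^{\lambda_d},t^{-\lambda_1},\dots,t^{-\lambda_d})\,\scrO_\infty^{2d}.
\]
The type has the parity of $n+e$. We fix one such $g_f$ for each $f$, and note that
\begin{equation}\label{eq:size}
\deg_t g_f^{\pm1}\le\pm n/2+\lambda_1(f)+O(1).
\end{equation}
For a prime $v\nmid f$, the matrix $g_f$ is invertible modulo $v^p$, and we define
\[
\ell_f(v)=g_f^{-1}\mathcal L_v\in\Lag_v.
\]

\begin{prop}\label{prop:anumber}
If $f\in\calH_n$ and $n\equiv e\bmod2$, then $\lambda(f)$ is the splitting type in \eqref{eq:split}, and $a(X_f)=\sum_i\lambda_i(f)$.
\end{prop}

\begin{proof}
An anti-invariant differential has the form $h\,\dd x/y=\phi\,\dd x/y^p$, where $\phi=hf^d$. It is exact if and only if $\phi\in V$. It is regular over the affine line if and only if $h\in A$. It is regular over infinity if and only if $\deg h\le(n+e)/2-2$, that is, $\deg\phi\le p(n+e)/2-2-ed$. So the bundle \eqref{eq:split} is $\mathcal E_f((n+e)/2)$. As all regular differentials are anti-invariant, its space of sections has dimension $a(X_f)$.
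\end{proof}

For a type $\lambda$, let $\mathrm{Fl}_\lambda$ be the set of isotropic flags in $\F_q^{2d}$ whose members have the dimensions $\#\{i:\lambda_i>c\}$, for $c\ge0$. Define
\[
\mu(\lambda)=\#\mathrm{Fl}_\lambda\cdot q^{-\sum_i2(d+1-i)\lambda_i}\prod_{i=1}^d(1-q^{1-2i}).
\]
We will see in \S\ref{sec:hecke} that this is the weight in Theorem \ref{thm-intro:equi}. Clearly
\begin{equation}\label{eq:tails}
\mu(\lambda)\gg q^{-N\lambda_1},\qquad\mu\{\lambda:\lambda_1>s\}\ll q^{-s}.
\end{equation}

\begin{lem}\label{lem:gf}
The sum of $\mu(\lambda)z^{\lambda_1+\dots+\lambda_d}$ over all even types is the right side of \eqref{eq:main}. In particular, $\mu$ is a probability measure on the even types.
\end{lem}

\begin{proof}
Put $Y=q^{-p}z$ and $F_m=\prod_{i=1}^m(1-q^iY)^{-1}$. The $q$-Vandermonde sum \cite[(II.7)]{GR} can be written as
\begin{equation}\label{eq:vdm}
\sum_{j=0}^m\binom mj_{\!q}q^{j^2}Y^jF_j\prod_{i=0}^{j-1}(1+bq^{-i})=F_m\prod_{i=1}^m(1+bq^iY).
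\end{equation}
Let $m_1\ge m_2\ge\cdots$ be the partition conjugate to $\lambda$, and put $m_0=d$. Then
\[
\#\mathrm{Fl}_\lambda\cdot q^{-\sum2(d+1-i)\lambda_i}z^{\sum\lambda_i}=\prod_{i=0}^{m_1-1}(1+q^{d-i})\prod_{j\ge1}\binom{m_{j-1}}{m_j}_{\!q}q^{m_j^2}Y^{m_j}.
\]
For fixed $m_1$, the factors with $j\ge2$ sum to $F_{m_1}$, by iterating \eqref{eq:vdm} with $b=0$. The sum over $m_1$ is then \eqref{eq:vdm} with $m=d$ and $b=q^d$. This gives \eqref{eq:main}, whose right side equals $1$ at $z=1$.
\end{proof}

\section{Polynomial solutions and tangent spaces}\label{sec:count}

Fix an integer $C\ge1$. A {\em system of size $n$} consists of at most $C$ polynomial equations $F(\bz)=0$ over $\scrO$ in $s\le C$ unknowns, together with a box
\[
\mathcal B=\{\bz\in\scrO^s:\deg_tz_i\le n_i\}.
\]
We require that the equations have degree at most $C$, that their coefficients have degree at most $Cn$, and that $|n_i|\le Cn$. Let $J(\bz)$ be the Jacobian matrix of $F$. The {\em tangent space} at a solution $\bz\in\mathcal B$ is the $\F_q$-vector space $\mathcal B\cap\Ker J(\bz)$.

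\begin{thm}\label{thm:count}
Let $\eps>0$, and let $n$ be large in terms of $q$, $C$ and $\eps$. For every $\tau\ge0$, a system of size $n$ has at most $q^{\tau+\eps n}$ solutions in $\mathcal B$ whose tangent space has dimension at most $\tau$.
\end{thm}

Call a solution {\em $\eps$-rigid} if every nonzero $\xi\in\scrO^s\cap\Ker J(\bz)$ satisfies $\delta(\xi)\ge\eps n$. The essential case is:

\begin{lem}\label{lem:rigid}
For $n$ large, a system of size $n$ has at most $q^{\eps n}$ solutions in $\mathcal B$ that are $\eps$-rigid.
\end{lem}

\begin{proof}
It suffices to bound, for each $r\le s$, the set $\mathcal S$ of such solutions with $\dim_K\Ker J(\bz)=r$. We will choose a large integer $k$, then a large integer $m$, and finally let $n\to\infty$. In this proof, implied constants may depend on $C$ and $\eps$, but not on $k$, $m$ or $n$.

{\em Step 1: two coordinate systems on jets.} Let $\bz\in\mathcal S$ and $J=J(\bz)$. Let $\gamma$ be the $s\times r$ matrix of a reduced basis of $\scrO^s\cap\Ker J$. This module is a direct summand, so there is a matrix $\alpha$ over $\scrO$ with $\alpha\gamma=1$. Since $1-\gamma\alpha$ kills $\Ker J$, there is a matrix $\beta$ over $K$ with
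\[
1=\gamma\alpha+\beta J.
\]
As the basis is reduced, the leading coefficient vectors of its members with respect to $\delta$ are independent. Choose $r$ rows on which they are independent, and invert the corresponding minor of $\gamma$. By rigidity, this gives a matrix $\alpha'$ over $K$ with
\[
\alpha'\gamma=1,\qquad\deg_t\alpha'\xi\le\delta(\xi)-\eps n\quad(\xi\in K^s).
\]
By Cramer's rule, and B\'ezout's identity for the maximal minors of $\gamma$, we can take all entries to have numerators and denominators of degree $O(n)$. Let $b(\bz)$ be the tuple of entries of $\bz,\gamma,\beta,\alpha'$. With normalized absolute values, and the sum over all places $\mathfrak p$ of $K$, we have
\begin{equation}\label{eq:height}
\textstyle\sum_{\mathfrak p}\log_q\max(1,|b(\bz)|_{\mathfrak p})=O(n).
\end{equation}

Define the Hasse derivatives by $\bz(t+T)=\sum_j\bz^{[j]}T^j$. For $1\le j\le k$, put $u_j(\bz)=\alpha\bz^{[j]}$ and $u'_j(\bz)=\alpha'\bz^{[j]}$. Since $\bz^{[j]}\in\mathcal B$,
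\begin{equation}\label{eq:twocharts}
u_j(\bz)\in\scrO^r,\qquad\deg_tu'_j(\bz)\le-\eps n.
\end{equation}
Differentiating $F(\bz)=0$ gives $J\bz^{[j]}+R_j=0$. Here each entry of $R_j$ is a sum of terms $c\,z_{i_1}^{[j_1]}\cdots z_{i_l}^{[j_l]}$, where $c$ is a Hasse derivative of a coefficient of $F$, and where $l\le C$, all $j_\nu<j$, and $\sum j_\nu\le j$. Hence
\begin{equation}\label{eq:recursion}
\bz^{[j]}=\gamma u_j-\beta R_j,\qquad u'_j=u_j-\alpha'\beta R_j.
\end{equation}

Now regard $b$ and the entries of $u_1,\dots,u_k$ as independent variables. Then \eqref{eq:recursion} recursively defines $\bz^{[j]}$ and $u'_j$ as polynomials over $\scrO$, the same for all $\bz\in\mathcal S$, and $u'_j-u_j$ involves only $b,u_1,\dots,u_{j-1}$. So $(b,u)\mapsto(b,u')$ is a triangular polynomial automorphism.

Give weight $1$ to the variables $b$ and to the symbols $c$, and weight $(C+3)(2j-1)$ to the entries of $u_j$. In each term of $R_j$ we have $\sum_{j_\nu>0}(2j_\nu-1)\le2j-2$. By induction,
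\[
\wt R_j\le(C+3)(2j-2)+C+1,\qquad\wt\bz^{[j]}\le\wt u_j+1,\qquad\wt u'_j\le\wt u_j.
\]
Each $c$ has degree at most $Cn$. So when a monomial of weight at most $W$ in $(b,u')$ is expanded in $(b,u)$, only monomials $\nu$ of weight at most $W$ occur, and
\begin{equation}\label{eq:drop}
\deg_t(\text{coefficient of }\nu)\le Cn(W-\wt\nu).
\end{equation}

{\em Step 2: an auxiliary polynomial.} Let $\Delta$ be the number of variables $(b,u)$, and let $\calM$ be the set of monomials of weight at most $W=(\Delta+1)m$. For $\nu\in\calM$, list the weight contributed by each variable, append $W-\wt\nu$, and divide by $m$. As $m\to\infty$, this vector becomes uniformly distributed on a simplex whose coordinates have mean $1$, variance less than $1$, and negative covariances.

For a set $I$ of variables, let $S(I)$ be the sum of the reciprocals of their weights, and let $\deg_I$ be the total degree in them. In the limit, $m^{-1}\deg_I\nu$ has mean $S(I)$ and variance $O(1)$, because $\sum j^{-2}$ converges. Let $S$ be the value of $S(\cdot)$ on the set of all variables; the variables $b$ contribute $O(1)$ to it.

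Let $I$ be a set of $u$-variables, and let $I^c$ be its complement among all the variables. By Chebyshev's inequality there is $\Omega=O(1)$ such that, for $m$ large, each of the sets
\begin{align*}
\calM'&=\{\nu\in\calM:\deg_b\nu\le\Omega m,\ \deg_u\nu\ge(S-\Omega)m\},\\
\calM''&=\{\nu\in\calM:\deg_b\nu\le\Omega m,\ \deg_{I^c}\nu\le(S-S(I)+\Omega)m\}
\end{align*}
contains at least three quarters of $\calM$. We may also assume that $W-\wt\nu$ has mean at most $2m$ on $\calM$.

We claim that there is a nonzero polynomial $G'$, supported on $\calM'$ and with coefficients in $\scrO$ of degree at most $H=4Cnm$, such that $G(b,u)=G'(b,u')$ is supported on $\calM''$. This is a linear system over $\F_q$ with at least $\frac34(H+1)\#\calM$ unknowns. By \eqref{eq:drop}, it has at most $(\frac14(H+1)+2Cnm)\#\calM$ equations, which is fewer.

{\em Step 3: vanishing.} Let $\bz\in\mathcal S$, and let $l\ge0$ be the multiplicity of $G$ at $(b(\bz),u(\bz))$. It is also the multiplicity of $G'$ at $(b(\bz),u'(\bz))$. The two Taylor forms of degree $l$ differ by a unipotent triangular substitution. Their lexicographically largest monomials, for an order with $b<u_1<\dots<u_k$, therefore have the same coefficient $\vartheta\in K^\times$.

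We estimate $\vartheta$ from $G$ at the finite places, and from $G'$ at infinity. By \eqref{eq:twocharts},
\begin{align*}
|\vartheta|_{\mathfrak p}&\le\max(1,|b(\bz)|_{\mathfrak p})^{\Omega m}\qquad(\mathfrak p\ne\infty),\\
|\vartheta|_\infty&\le\max(1,|b(\bz)|_\infty)^{\Omega m}\,q^{H-\eps n((S-\Omega)m-l)}.
\end{align*}
The product formula and \eqref{eq:height} give $l\ge(S-O(1))m$. Hence there is $\Omega_1=O(1)$ such that $l>\deg_{I^c}G$ whenever $S(I)>\Omega_1$.

In that case, view $G$ as a polynomial in the variables $I^c$, and let $G_I\ne0$ be the coefficient of a monomial of largest degree. It involves only the variables $I$. It is a partial Hasse derivative of $G$ of order less than $l$, so it vanishes at $u(\bz)$ for every $\bz\in\mathcal S$.

{\em Step 4: counting.} Consider the common zero set in $\mathbb A^\Delta_{\overline K}$ of all the $G_I$ with $S(I)>\Omega_1$. By B\'ezout's inequality, the number and the degrees of its components are bounded independently of $n$. Let $Y$ be a component. Run through the $u$-variables in order of increasing $j$, keeping each one that is algebraically independent on $Y$ of those already kept. The resulting set $I$ satisfies $S(I)\le\Omega_1$.

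For a power $P\le k$ of $p$, let $Y_P$ be the closure of the image of $Y$ under $(\bz^{[0]},\dots,\bz^{[P-1]})$. Its dimension is at most $O(1)$ plus the number of variables in $I$ with $j<P$. Thus
\[
\sum_{P}\frac{\dim Y_P}{P}\ll1+S(I)\ll1,
\]
and so $\dim Y_P\ll P/\log k$ for some $P$. The degree of $Y_P$ is bounded independently of $n$.

Write $\bz=\sum_{i<P}t^i\bz_i$ with $\bz_i\in\F_q[t^P]^s$. For $j<P$ we have $\bz^{[j]}=\sum_i\binom ijt^{i-j}\bz_i$, which is an invertible linear change of coordinates. Each coordinate of $\bz_i$ lies in a fixed set of at most $q^{Cn/P+1}$ elements. A variety meets a grid with sides of size $\Sigma$ in at most $\deg\cdot\,\Sigma^{\dim}$ points. Therefore $\#\mathcal S\le q^{O(n/\log k)}$ for $n$ large, and the lemma follows on taking $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\bz$ be a solution with nonzero tangent space. After multiplying by a power of $t$, we find a tangent vector $\xi$ with $\deg_t\xi_i=n_i$ for some $i$. Lowering this $n_i$ by one lowers the dimension of $\mathcal B\cap\Ker J(\bz)$. So, if the tangent space has dimension at most $\tau$, at most $\tau$ such steps make it zero. Now lower every $n_i$ by a further $\lceil\eps n\rceil$, and call the resulting box $\mathcal B'$.

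There are $n^{O(1)}$ possibilities for $\mathcal B'$, each of index at most $q^{\tau+s\lceil\eps n\rceil}$ in $\mathcal B$. If $\bz_0$ is a fixed representative of the coset of $\bz$, then $\bz-\bz_0$ is an $\eps$-rigid solution of $F(\bz_0+\cdot)=0$ in $\mathcal B'$. This is a system of size $n$ for a larger $C$. By Lemma \ref{lem:rigid}, the number of solutions is at most $n^{O(1)}q^{\tau+(s+1)\eps n+s}$. As $\eps$ is arbitrary, we are done.
\end{proof}

\section{Level structures}\label{sec:level}

We return to the setting of \S\ref{sec:exact}. The aim of this section is to show that the Lagrangians $\ell_f(v)$ are close to uniform on a logarithmic scale.

\begin{thm}\label{thm:flat}
There is $\theta>0$ with the following property. For every $\eps\in(0,1)$ there is $c>0$ such that, for $n$ large, there is a set $\calG_n\subseteq\calH_n$ with $\Prob_n(\calG_n)\ge1-q^{-cn}$ and
\[
\Prob_n\bigl(f\in\calG_n,\ v_i\nmid f\text{ and }\ell_f(v_i)=\ell_i\text{ for all }i\bigr)\le q^{\eps n}\prod_{i=1}^r\frac1{\#\Lag_{v_i}}
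\]
for all distinct primes $v_1,\dots,v_r$ of total degree at most $\theta n$, and all $\ell_i\in\Lag_{v_i}$.
\end{thm}

We begin with a crude bound on the splitting type.

\begin{lem}\label{lem:crude}
For $\eps>0$ and $n$ large, $\Prob_n(\lambda_1(f)>\eps n)\le q^{-\eps n}$.
\end{lem}

\begin{proof}
If $\lambda_1(f)>\eps n$, then $g_fe_1=hf^d$ with $h\ne0$ of degree $m\le n/2-p\eps n+O(1)$. Fix $m$, and consider the equation $\sfc(hf^d)=0$ in the box $\deg f\le n$, $\deg h\le m$. A tangent vector $(\dot f,\dot h)$ is subject to the condition
\[
\phi:=f^{d-1}(f\dot h+d\cdot h\dot f)\in V.
\]
Put $u=\gcd(f,h)$ and $j=\deg u\le m$. The map $(\dot f,\dot h)\mapsto\phi$ has kernel of dimension at most $j+1$. Its image consists of elements of $V(uf^{d-1})$ of degree at most $dn+m$.

By Lemma \ref{lem:dual}, the successive minima of $V(uf^{d-1})$ add up to $(d-1)n+j$, and the nonzero elements of its dual have degree at least $-dn-j$ in $x$. So every successive minimum is at most $(dn+m)/p+1$. The tangent space therefore has dimension at most
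\[
j+\frac{2d}{p}(dn+m)-(d-1)n-j+O(1)=n+\frac{2d}{p}\Bigl(m-\frac n2\Bigr)+O(1)\le n-2\eps n+O(1).
\]
Apply Theorem \ref{thm:count} and sum over $m$.
\end{proof}

We will now count pairs $(f,g_f)$. Write $g^*$ for the symplectic adjoint of $g$, and consider the equations
\begin{equation}\label{eq:system}
g^*g=f^p,\qquad ge_i=h_if^d\quad(1\le i\le2d),
\end{equation}
with unknowns $f,h_1,\dots,h_{2d}\in A$ and $g\in\operatorname{End}_\scrO(\Lambda_1)$. Given $\sigma\le n$, we use the box $\deg f\le n$, $\deg_tg\le n/2+\sigma+O(1)$, $\deg h_i\le2pn$. By \eqref{eq:size}, each $f\in\calH_n$ with $\lambda_1(f)\le\sigma$ gives a solution with $g=g_f$.

Let $\calT_f$ be the $\scrO$-module of those $X\in\fsp(V)$ for which there is $u\in A$ with
\begin{equation}\label{eq:T}
g_fX\phi\equiv uf^{-1}g_f\phi\pmod{f^dA}\qquad\text{for all }\phi\in\Lambda_1.
\end{equation}
For $\xi\in L$, define $D_\xi\colon V\to V$ by $D_\xi\phi=\partial(\xi\phi)$. As $\langle D_\xi\phi,\psi\rangle=\sfc(\xi\phi\psi)$ is symmetric, $D_\xi$ lies in $\fsp(V)$. These operators give the action of the Witt algebra $\operatorname{Der}_K(L)$ on exact forms.

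\begin{lem}\label{lem:T}
Let $f\in\calH_n$.
\begin{enumerate}
\item We have $\fsp(\Lambda_1)\subseteq\calT_f$, and the quotient embeds in $A/fA$.
\item We have $g_f^{-1}D_\xi g_f\in\calT_f$ for all $\xi\in A$.
\item Suppose that $\lambda_1(f)\le\sigma$. A tangent vector to \eqref{eq:system} at the corresponding solution gives an element $X=g_f^{-1}\dot g$ of $\calT_f$ with $\deg_tX\le2\sigma+O(1)$. The kernel of this assignment has dimension at most one.
\end{enumerate}
\end{lem}

\begin{proof}
At each root of $f$, some element of $\Lambda_f$ vanishes to order exactly $d$. So \eqref{eq:T} determines $u$ modulo $f$, and $f\mid u$ if and only if $X\Lambda_1\subseteq\Lambda_1$. This gives (1). For (2), take $u=d\cdot\xi\,\partial f$.

For (3), the derivative of $f^p$ is zero, so $X^*+X=0$. Differentiating the other equations gives \eqref{eq:T} with $u=d\cdot\dot f$, and the degree bound follows from \eqref{eq:size}. If $X=0$, then $\dot f\in\F_qf$, and $\dot f$ determines the $\dot h_i$.
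\end{proof}

The trace form is perfect on $\fsp(\Lambda_1)$, since $p$ is odd. So the dual of $\calT_f$ is a sublattice of $\fsp(\Lambda_1)$. Choose a reduced basis $Y_1,\dots,Y_N$ of it, with degrees $m_i=m_i(f)$. By Lemma \ref{lem:T}(1), we may assume that
\[
0\le m_1\le\dots\le m_N,\qquad m_1+\dots+m_N\le n.
\]
The element $X$ of Lemma \ref{lem:T}(3) is determined by its coordinates
\begin{equation}\label{eq:coords}
a_i=\tr(XY_i)\in\scrO,\qquad\deg_ta_i\le m_i+2\sigma+O(1).
\end{equation}
To impose congruences on $g_f$ efficiently, we need every $m_i$ to be large.

\begin{prop}\label{prop:free}
There is $\theta>0$ such that $\Prob_n(m_1(f)<\theta n)\le2q^{-\theta n}$ for $n$ large.
\end{prop}

The algebraic input is the following.

\begin{lem}\label{lem:witt}
Let $W\subseteq\fsp(V)$ be a $K$-subspace of dimension at most $N/2$, with $[D_\xi,W]\subseteq W$ for all $\xi$. If $f\in\calH_n$, and if $0\ne Y\in W$ preserves $\Lambda_f$, then $\deg_tY\ge n/p-O(1)$.
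\end{lem}

\begin{proof}
The symplectic form identifies $\fsp(V)$ with the symmetric tensors in $V\otimes_KV$. Write $x_1=x\otimes1=\eta+\zeta$ and $x_2=1\otimes x=\eta-\zeta$, so that
\[
L\otimes_KL=K[\eta,\zeta]/(\eta^p-t,\zeta^p).
\]
The symmetric tensors are those that are even in $\zeta$. The operator $D_\xi$ acts by
\[
D_\xi\Phi=\partial_\eta(\xi_+\Phi)+\partial_\zeta(\xi_-\Phi),\qquad\xi_\pm=\tfrac12\bigl(\xi(x_1)\pm\xi(x_2)\bigr),
\]
and preserves the powers of the ideal $(\zeta)$. No nonzero multiple of $\zeta^{p-1}$ lies in $V\otimes V$, because $1\otimes\sfc$ sends $\phi(x_1)(x_1-x_2)^{p-1}$ to $\phi$. Comparing dimensions, we see that reduction modulo $\zeta^{p-1}$ identifies $\fsp(V)$ with
\[
M=\bigoplus_{j=0,2,\dots,p-3}K(\eta)\zeta^j.
\]

We first show that $W=\zeta^{j_0}M$ for some even $j_0$. The operator $D_1=\partial_\eta$ satisfies $D_1^p=0$. Its kernel is spanned by the $\zeta^j$, on which $D_x$ has the distinct eigenvalues $j+2$. So the set $I=\{j:\zeta^j\in W\}$ is nonempty, and $\dim W\le p\cdot\#I$. For $j\le p-5$ we compute
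\[
D_{x^2}^2\zeta^j=2(j+2)\bigl((2j+5)\eta^2+\zeta^2\bigr)\zeta^j,\qquad D_{x^3}\zeta^j=\bigl(3(j+2)\eta^2+(j+6)\zeta^2\bigr)\zeta^j.
\]
Since $(2j+5)(j+6)-3(j+2)=2(j+3)(j+4)$ is nonzero modulo $p$, we find that $j\in I$ implies $j+2\in I$. Next, for all even $j\le p-3$,
\[
D_\xi(\phi\zeta^j)\equiv\bigl(\xi\phi'+(j+2)\xi'\phi\bigr)\zeta^j\pmod{\zeta^{j+2}},
\]
where $\xi$ and $\phi$ are evaluated at $\eta$. From $\phi=1$ we reach $1,\eta,\dots,\eta^{p-2}$, and from $\phi=\eta$ and $\xi=x^{p-1}$ we reach $-(j+1)\eta^{p-1}$. Hence $W\supseteq\zeta^{j_0}M$ with $j_0=\min I$, and equality holds by dimension. The bound $\dim W\le N/2$ now says that $j_0\ge d$.

The tensor $\Phi=f^pY$ lies in $\Lambda_f\otimes_\scrO\Lambda_f$. By the above,
\[
\Phi=\phi(\eta)\zeta^j+(\text{higher powers of }\zeta),
\]
where $\phi$ is a nonzero polynomial and $j$ is even, with $d\le j\le2d-2$. We claim that $f^{p+1}\mid\phi$. This proves the lemma, since $\deg\phi\le p(n+\deg_tY)+O(1)$.

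To prove the claim, extend the constants and translate a given root of $f$ to $0$. Elements of $\Lambda_f$ then involve only monomials $x^i$ with $i\ge d$ and $i\not\equiv2d\bmod p$. So $\Phi=(x_1x_2)^d\Psi$, where $\Psi$ involves only monomials $x_1^ix_2^{i'}$ with $i\not\equiv d\bmod p$. We have $\Psi=\psi(\eta)\zeta^j+\cdots$, with $\phi=\eta^{2d}\psi$.

The ring of polynomials in $x_1,x_2$ modulo $x_1^p-x_2^p$ is graded, and has no relations in degrees below $p$. Since $\Psi$ is even in $\zeta$, its components of degrees $j$ and $j+1$ are $\psi(0)\zeta^j$ and $\psi'(0)\eta\zeta^j$. Up to nonzero constants, the coefficient of $x_1^dx_2^{j-d}$ in $\zeta^j$ and that of $x_1^dx_2^{j+1-d}$ in $\eta\zeta^j$ are
\[
\binom jd\qquad\text{and}\qquad\binom jd-\binom j{d-1}=\frac{j+1-2d}{j+1}\binom{j+1}d.
\]
Both are nonzero modulo $p$. Hence $\psi(0)=\psi'(0)=0$, and $\phi$ vanishes to order at least $2d+2=p+1$.
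\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Let $B$ be a large constant, and put $\theta=B^{-N-1}$. The implied constants below do not depend on $B$. By Lemma \ref{lem:crude}, it suffices to count those $f$ with $m_1<\theta n$ and $\lambda_1(f)\le\sigma:=\theta n$.

By the pigeonhole principle, there is $\rho\in\{\theta,B\theta,\dots,B^{N-1}\theta\}$ such that no $m_i$ lies in $[\rho n,B\rho n)$. Let $r\ge1$ be the number of $m_i$ less than $\rho n$. Put $D'_l=g_f^{-1}D_{x^l}g_f$ for $0\le l<p$. By Lemma \ref{lem:T}(2) and \eqref{eq:size}, the traces
\[
c_{il}=\tr(Y_iD'_l)\qquad(1\le i\le r,\ 0\le l<p)
\]
are polynomials of degree $O(\rho n)$. For each $\rho$ there are thus $q^{O(\rho n)}$ possibilities for $r$, for $Y_1,\dots,Y_r$, and for the $c_{il}$. Fix these data, and add to \eqref{eq:system} the equations
\[
\tr(Y_i\,g^*D_{x^l}\,g)=c_{il}f^p.
\]
A tangent vector now satisfies $\tr([Y_i,D'_l]X)=0$ for all $i\le r$ and all $l$. We claim that the tangent space has dimension at most $n-B\rho n+O(\rho n)$. If $r=N$, this is clear from \eqref{eq:coords}.

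Suppose that $r<N$, and let $W$ be the $K$-span of $Y_1,\dots,Y_r$. Both $W$ and its orthogonal complement $W^\perp$ in $\fsp(V)$ contain nonzero elements of $\fsp(\Lambda_1)$ of degree $O(\rho n)$, by Cramer's rule. Their conjugates by $g_f$ preserve $\Lambda_f$, and still have degree $O(\rho n)$. If $W$ were stable under bracket with all the $D'_l$, then so would be $W^\perp$, and Lemma \ref{lem:witt} would apply to $g_fWg_f^{-1}$ or to $g_fW^\perp g_f^{-1}$. As $\rho\le B^{-2}$, this is impossible for $B$ large.

So some $[Y_i,D'_l]$ lies outside $W$. The corresponding equation expresses a coordinate $a_j$ with $j>r$ in terms of the other coordinates. Since $m_j\ge B\rho n$, the claim follows from \eqref{eq:coords}.

By Theorem \ref{thm:count}, each $\rho$ contributes at most $q^{n-B\rho n+O(\rho n)}$ polynomials $f$. For $B$ large, this is at most $q^{n-2\theta n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
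Take $\theta$ from Proposition \ref{prop:free}, and put $\sigma=\eps n/4N$. Let $\calG_n$ be the set of $f$ with $m_1(f)\ge\theta n$ and $\lambda_1(f)\le\sigma$. It has the required size, by Lemma \ref{lem:crude} and Proposition \ref{prop:free}.

Put $Q=(v_1\cdots v_r)^p\in\scrO$, so that $\deg_tQ\le\theta n$. Let $g_0$ be a matrix of degree less than $\deg_tQ$ which is an invertible similitude modulo $Q$. We count those $f\in\calG_n$, prime to $Q$, for which $g_f$ is a scalar multiple of $g_0$ modulo $Q$. To do so, add to \eqref{eq:system} the equation
\[
g=\kappa g_0+QZ,
\]
with new unknowns $\kappa\in\scrO$ of degree less than $\deg_tQ$, and a matrix $Z$ of degree at most $2n$.

For a tangent vector, $X$ is congruent modulo $Q$ to the scalar $\dot\kappa/\kappa$. As $X^*=-X$, this scalar is zero. Hence $\dot\kappa=0$, and $\dot Z$ is determined by $X$. Moreover $X\in Q\calT_f$, since $\calT_f$ agrees with $\fsp(\Lambda_1)$ at the primes dividing $Q$. By \eqref{eq:coords}, and since every $m_i\ge\deg_tQ$, the tangent space has dimension at most
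\[
n-N\deg_tQ+\eps n/2+O(1).
\]
By Theorem \ref{thm:count}, each element of $\mathrm{PGSp}_{2d}(\scrO/Q)$ is therefore attained with probability at most $q^{\eps n-N\deg_tQ}$. This group has order at most $q^{N\deg_tQ}$, and it acts transitively on $\prod_i\Lag_{v_i}$. The theorem follows on summing over the elements that carry $(\ell_i)$ to $(\mathcal L_{v_i})$.
\end{proof}

\section{Hecke modifications at two primes}\label{sec:hecke}

Put $R=4N$. In this section we prove:

\begin{thm}\label{thm:two}
For every $\eps\in(0,1)$ there is $c>0$ such that the following holds for $n$ large. Let $D,D'$ be integers and $s$ a real number, with
\[
D\ge n^{1/5},\qquad RD\le D'\le2RD,\qquad1\le s\le D,\qquad D^2\le csn.
\]
Choose independently $f\in\calH_n$, a prime $w$ of degree $D$, and a prime $v$ of degree $D'$. Then, for every set $E$ of types,
\[
\Prob\bigl(\gcd(f,vw)=1,\ \lambda(fvw)\in E\bigr)\le q^{\eps s}\bigl(\mu(E)+2q^{-s/8}\bigr)+\Prob_n(\lambda_1(f)>D)+q^{-cn}.
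\]
\end{thm}

We first recall the automorphic setting. Let $\bfG=\mathrm{PGSp}_{2d}$, and give $\mathcal X=\bfG(K)\backslash\bfG(\mathbb A_K)$ its invariant probability measure. Let $\calK\subset\bfG(\mathbb A_K)$ be the standard maximal compact subgroup. Then $\mathcal X/\calK$ is the set of types, with $\lambda$ represented by
\[
y_\lambda=\operatorname{diag}(t^{\lambda_1},\dots,t^{\lambda_d},t^{-\lambda_1},\dots,t^{-\lambda_d})\in\bfG(K_\infty).
\]
By a {\em character} of $\mathcal X$ we mean a quadratic id\`ele class character composed with the multiplier. The unramified ones are $1$ and the parity of the type.

The automorphism group of the bundle of type $\lambda$ is an extension of the centralizer of $\lambda$ in $\bfG(\F_q)$ by the spaces $H^0(\mathbb P^1,\scrO(\langle\alpha,\lambda\rangle))$, for the roots $\alpha$ with $\langle\alpha,\lambda\rangle>0$. The sum of these $\langle\alpha,\lambda\rangle$ is $\sum2(d+1-i)\lambda_i$, so the order of the group is inversely proportional to $\mu(\lambda)$. The two parities have equal measure, since a nontrivial character has integral zero. By Lemma \ref{lem:gf}, the orbit $y_\lambda\calK$ therefore has measure $\mu(\lambda)/2$, and $\mu$ is a probability measure on the types of each parity.

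For $\ell\in\Lag_v$, let $\gamma_\ell\in\bfG(K_v)$ be the class of a similitude carrying $\scrO_v^{2d}$ onto the preimage of $\ell$. For $\ell\in\Lag_v$ and $\ell'\in\Lag_w$ with $v\ne w$, write $\lambda[\ell,\ell']$ for the type of $y_\lambda\gamma_\ell\gamma_{\ell'}$. Applying $g_f^{-1}$ to the pair $(\Lambda_{fvw},M_\infty)$, we obtain
\begin{equation}\label{eq:hecke}
\lambda(fvw)=\lambda(f)[\ell_f(v),\ell_f(w)]\qquad\text{if }\gcd(f,vw)=1.
\end{equation}

On $\bfG(\scrO_v)$-invariant functions, define $T_v\Phi(y)=\E_{\ell\in\Lag_v}\Phi(y\gamma_\ell)$. Let $L^2_0$ be the orthogonal complement of the characters in $L^2(\mathcal X)$. We need the standard bound
\begin{equation}\label{eq:gap}
\|T_v\Phi\|_2\le2|v|^{-1/2}\|\Phi\|_2\qquad\text{for all }\bfG(\scrO_v)\text{-invariant }\Phi\in L^2_0.
\end{equation}
For $d=1$, this holds because the cuspidal spectrum is tempered by Drinfeld's theorem \cite{Drinfeld}, while the continuous spectrum is induced from unitary characters.

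For $d\ge2$, it follows from Oh's theorem \cite[Theorem 1.1]{Oh}, which includes the following statement. Consider a unitary representation of $\bfG(K_v)$ with no nonzero $\Sp_{2d}(K_v)$-fixed vector. Then the matrix coefficient of two $\bfG(\scrO_v)$-fixed unit vectors at a dominant diagonal element $a$ is at most $\Xi(\operatorname{diag}(\alpha(a),1))$ in absolute value, for each positive root $\alpha$. Here $\Xi$ is the Harish-Chandra function of $\mathrm{PGL}_2(K_v)$. By strong approximation for $\Sp_{2d}$, this applies to $L^2_0$. For the double coset of $\gamma_\ell$ and a long root, the bound is $2|v|^{1/2}/(|v|+1)$, which gives \eqref{eq:gap}.

In the next lemma, the Lagrangians at the smaller primes are arbitrary.

\begin{lem}\label{lem:variance}
Let $\lambda$ be a type with $\lambda_1\le D$, and let $v$ be a prime of degree at least $RD$. For each prime $w$ of degree $D$, let $\ell_w\in\Lag_w$. Let $E$ be a set of types which have the common parity of the $\lambda[\ell,\ell_w]$. Then
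\[
\E_{\ell\in\Lag_v}\bigl|\Prob_w(\lambda[\ell,\ell_w]\in E)-\mu(E)\bigr|^2\ll q^{-D/2}.
\]
\end{lem}

\begin{proof}
Let $\phi$ be the function on $\mathcal X/\calK$ which equals $1_E-\mu(E)$ on types of the given parity, and zero on the others. Then $|\phi|\le1$ and $\phi\in L^2_0$. The left side is
\[
\E_{w,w'}\,T_v\Phi_{w,w'}(y_\lambda),\qquad\Phi_{w,w'}(y)=\phi(y\gamma_{\ell_w})\,\phi(y\gamma_{\ell_{w'}}).
\]
The terms with $w=w'$ contribute $O(Dq^{-D})$.

Fix $w\ne w'$, and write $\Phi=\Phi_{w,w'}$. It is invariant under the stabilizer $\calK'\subseteq\calK$ of $\ell_w$ and $\ell_{w'}$, which has index at most $q^{2ND}$. Every unit is the multiplier of a similitude fixing a given Lagrangian, so $\Phi$ is orthogonal to the ramified characters. Let $\chi$ be one of the two unramified characters. The function $\chi(y)\phi(y\gamma_{\ell_{w'}})$ is $\bfG(\scrO_w)$-invariant. Averaging over $\bfG(\scrO_w)$ and using \eqref{eq:gap}, we get
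\[
\Bigl|\int_{\mathcal X}\Phi\chi\Bigr|\le\|T_w\phi\|_2\le2q^{-D/2}.
\]
So $\Phi$ differs pointwise by at most $4q^{-D/2}$ from its projection $\Phi_0$ to $L^2_0$.

The function $T_v\Phi_0$ is constant on $y_\lambda\calK'$, which has measure $\gg q^{-3ND}$ by \eqref{eq:tails}. By \eqref{eq:gap} again,
\[
|T_v\Phi_0(y_\lambda)|\ll q^{3ND/2}|v|^{-1/2}\le q^{-D/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We may assume that all types in $E$ have the parity of $n+D+D'+e$. Apply Theorem \ref{thm:flat} with $\eps_0=\eps\theta/32R$, and let $\calG$ be the set of $f\in\calG_n$ with $\lambda_1(f)\le D$. Put
\[
m=\lfloor D/s\rfloor,\qquad r=\lfloor\theta n/D'\rfloor,\qquad\eta=q^{-s/8}.
\]
Then $s\le D/m\le2s$ and $D\le mD\le cn$. We take $c$ so small that $\Prob_n(\calG_n)\ge1-q^{-cn}$, that $Nc\le\eps_0$, and that $rD\ge\theta n/4R$.

For $w\mid f$, define $\ell_f(w)$ arbitrarily. For $f\in\calG$, put
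\[
\pi(f)=\Prob_{v,w}\bigl(v\nmid f,\ \lambda(f)[\ell_f(v),\ell_f(w)]\in E\bigr),
\]
and put $\pi(f)=0$ for $f\notin\calG$. By \eqref{eq:hecke} and H\"older's inequality, it suffices to prove that
\begin{equation}\label{eq:moment}
\E_f\,\pi(f)^m\le q^{\eps D/2}(\mu(E)+2\eta)^m.
\end{equation}

For $f\in\calG$ and a tuple $\mathbf w=(w_1,\dots,w_m)$ of primes of degree $D$, put
\begin{gather*}
S_v=\{\ell\in\Lag_v:\lambda(f)[\ell,\ell_f(w_i)]\in E\text{ for all }i\},\\
\alpha(f,\mathbf w)=\E_v\frac{\#S_v}{\#\Lag_v},\qquad\beta(f,\mathbf w)=\Prob_v\bigl(v\nmid f,\ \ell_f(v)\in S_v\bigr).
\end{gather*}
Jensen's inequality gives $\pi(f)^m\le\E_{\mathbf w}\beta(f,\mathbf w)$. On the other hand, Lemma \ref{lem:variance} and Chebyshev's inequality give
\begin{equation}\label{eq:alpha}
\E_{\mathbf w}\alpha(f,\mathbf w)=\E_{v,\ell}\,\Prob_w\bigl(\lambda(f)[\ell,\ell_f(w)]\in E\bigr)^m\le(\mu(E)+\eta)^m+O(\eta^{-2}q^{-D/2}).
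\end{equation}

It remains to compare $\beta$ with $\alpha$. Fix $\mathbf w$, and call $f\in\calG$ {\em exceptional} if
\[
\beta(f,\mathbf w)>q^{\eps D/2}\alpha(f,\mathbf w)+q^{-D}.
\]
Partition $\calG$ according to $\lambda(f),\ell_f(w_1),\dots,\ell_f(w_m)$. There are at most $(2D+1)^dq^{NmD}\le q^{2\eps_0n}$ classes. On each class, the sets $S_v$ and the number $\alpha$ are constant.

Consider a class that contains an exceptional $f$, so that $\alpha>0$. Choose independent primes $v_1,\dots,v_r$ of degree $D'$. Consider the event that they are distinct, and that $v_i\nmid f$ and $\ell_f(v_i)\in S_{v_i}$ for all $i$. Since $D\ge n^{1/5}$, there are more than $rq^D$ primes of degree $D'$. So, for each exceptional $f$, this event has probability at least
\[
(\beta-q^{-D})^r\ge q^{\eps Dr/2}\alpha^r\ge q^{4\eps_0n}\alpha^r.
\]
But by Theorem \ref{thm:flat}, the probability that a random $f\in\calH_n$ lies in the class and the event occurs is at most $q^{\eps_0n}\alpha^r$. The exceptional members of the class thus have probability at most $q^{-3\eps_0n}$. Summing over the classes, we find that $f$ is exceptional with probability at most $q^{-\eps_0n}\le q^{-D}$.

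Averaging over $f$ and $\mathbf w$, and using \eqref{eq:alpha}, we obtain
\[
\E_f\,\pi(f)^m\le q^{\eps D/2}\bigl((\mu(E)+\eta)^m+O(q^{-D/4})\bigr)+2q^{-D}.
\]
Since $\eta^m\ge q^{-D/8}$, this gives \eqref{eq:moment} for $n$ large.
\end{proof}

\section{The limiting distribution}\label{sec:limit}

We can now prove the equidistribution theorem.

\begin{thm}\label{thm:equi}
For every set $E$ of even types, $\Prob_n(\lambda(f)\in E)\to\mu(E)$ as $n\to\infty$ with $n\equiv e\bmod2$.
\end{thm}

The first lemma lets us regard a random polynomial as a product $fvw$.

\begin{lem}\label{lem:TK}
Let $n^{1/5}\le D_0$ and $2D_0\le D_1\le n/20R$, and let $\mathcal S\subseteq\calH_n$. There are integers $D\in[D_0,D_1]$ and $D'\in[RD,2RD]$ such that
\[
\Prob_n(\mathcal S)\le\Prob(fvw\in\mathcal S)+O\bigl(\log(D_1/D_0)^{-1/2}\bigr),
\]
where $f\in\calH_{n-D-D'}$ and the primes $w,v$ of degrees $D,D'$ are chosen independently.
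\end{lem}

\begin{proof}
Let $\Pi$ be the set of pairs $(v,w)$ whose degrees lie in these ranges. Let $\omega(h)$ be the number of pairs in $\Pi$ with $vw\mid h$, and put
\[
M=\sum_\Pi\frac1{|v||w|}\asymp\log(D_1/D_0).
\]
For a monic squarefree $u$ of degree at most $n/3$, we have
\[
\Prob_n(u\mid h)=q^{-\deg u}\,\Prob_{n-\deg u}(\gcd(f,u)=1).
\]
This is at most $q^{-\deg u}$, and hence also at least $q^{-\deg u}(1-\sum_{v\mid u}|v|^{-1})$. So $\E\,\omega\ge M(1-2q^{-D_0})$.

For a fixed prime, the sum of $1/|v'|$ over its partners $v'$ in $\Pi$ is $O(1)$. Separating disjoint from overlapping pairs, we get $\E\,\omega^2\le M^2+O(M)$. Thus $\E(\omega-M)^2=O(M)$, and
\[
\Prob_n(\mathcal S)\le\frac{\E(1_{\mathcal S}\,\omega)}{M}+O(M^{-1/2})=\sum_\Pi\frac{\Prob_{n-\deg vw}(fvw\in\mathcal S)}{M|v||w|}+O(M^{-1/2}).
\]
The last sum is a convex combination of the probabilities in the statement.
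\end{proof}

To use Theorem \ref{thm:two} with $s$ bounded, we need $\lambda_1(f)$ to be much smaller than $\sqrt n$, whereas Lemma \ref{lem:crude} gives only $o(n)$. We close this gap by applying the same theorem with $s$ large.

\begin{lem}\label{lem:descent}
As $n\to\infty$ through all integers, $\Prob_n(\lambda_1(f)>n^{1/4})\to0$.
\end{lem}

\begin{proof}
Put $b_n(u)=\Prob_n(\lambda_1(f)>un)$. Let $\kappa>0$ be a small constant, and suppose that $n^{-3/4}\le u\le\kappa$. Apply Lemma \ref{lem:TK} with $D_0=u^{3/4}n$ and $D_1=u^{2/3}n$. Then apply Theorem \ref{thm:two} in degree $n'=n-D-D'$, with
\[
\eps=1/16,\qquad s=un,\qquad E=\{\lambda:\lambda_1>s\}.
\]
Its hypotheses hold for $\kappa$ small, because $D^2\le u^{1/3}sn$. By \eqref{eq:tails}, its first term is $O(q^{-s/16})$, where $s\ge n^{1/4}$. So, for $n$ large,
\begin{equation}\label{eq:step}
b_n(u)\le b_{n'}(u^{3/4})+O\bigl(\log(1/u)^{-1/2}\bigr)\qquad\text{for some }n'\in[(1-3Ru^{2/3})n,\,n].
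\end{equation}

Now put $u_0=n^{-3/4}$ and $u_{i+1}=u_i^{3/4}$, and iterate \eqref{eq:step} until $u_j>\kappa$. For $\kappa$ small we have $3R\sum_{i<j}u_i^{2/3}\le1/2$, so all the degrees that occur lie in $[n/2,n]$. For $i\ge1$ we have $u_i\ge n^{-9/16}\ge(n/2)^{-3/4}$, so each step is legitimate. The error terms form a geometric progression. Therefore
\[
b_n(n^{-3/4})\le\max_{n/2\le n'\le n}b_{n'}(\kappa)+O\bigl(\log(1/\kappa)^{-1/2}\bigr).
\]
The first term tends to zero by Lemma \ref{lem:crude}, and $\kappa$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Fix $s>1$. Apply Lemma \ref{lem:TK} with $D_0=n^{1/4}$ and $D_1=n^{1/3}$, and then Theorem \ref{thm:two} with $\eps=s^{-2}$. By Lemma \ref{lem:descent},
\[
\limsup_n\Prob_n(\lambda(f)\in E)\le q^{1/s}\bigl(\mu(E)+2q^{-s/8}\bigr).
\]
Letting $s\to\infty$, we see that the upper limit is at most $\mu(E)$. The same holds for the complement of $E$ in the set of even types. Since $\lambda(f)$ is even when $n\equiv e\bmod2$, and $\mu$ has total mass one on the even types, the theorem follows.
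\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:equi}, for both values of $e$, to the set of even types with $\sum_i\lambda_i=a$. By Proposition \ref{prop:anumber}, the limit $P_a$ exists and is the measure of this set. Lemma \ref{lem:gf} then gives \eqref{eq:main}.
\end{proof}

\end{document}
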